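\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cross}{cr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}

\newtheorem{theo}{\sc{Theorem}}[section]
\newtheorem{lemm}[theo]{\sc{Lemma}}
\newtheorem{cor}[theo]{\sc{Corollary}}

\begin{document}

\title{Failure of the Lions--Perthame--Tadmor Conjecture for Fluxes of Finite Smoothness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.}\ We study bounded entropy solutions of
$$
\frac{\partial u}{\partial t}+\dv f(u)=0,\quad t>0,\ x\in\R^d,
$$
where $f$ satisfies the nonlinearity condition of Lions, Perthame and Tadmor with an exponent $\alpha\in(0,1)$. In 1994 these authors proved that solutions gain up to $\alpha/(2+\alpha)$ derivatives in $L_1$, and conjectured that they gain up to $\alpha$. We disprove this conjecture in every dimension and in every class $C^k$ with $k$ finite: it fails for $f'\in C^\beta$ whenever $\alpha\beta<1$.

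In dimension one we find the exact exponent for all $\alpha$ and $\beta$. For $C^2$ fluxes it is $\alpha/(2-\alpha)$. We also give a necessary and sufficient condition on the flux for bifractal bounds on the structure functions, uniform in the viscosity and in the initial condition. For $d\ge2$ and $C^2$ fluxes the exponent is at most $\alpha/(2+\alpha-2\alpha^2)$, so the 1994 theorem is within $\alpha^3$ of being optimal. The bifractal bounds are in the spirit of those obtained by Boritchev \cite{Bor} for Burgers turbulence.

\tableofcontents

\section{Introduction}

\subsection{Setting}\label{introset}

Consider the scalar conservation law
\begin{equation}\label{law}
u_t+\dv f(u)=0,\quad x\in\R^d,\qquad 0\le u(0,\cdot)=u_0\le1,
\end{equation}
where $f:[0,1]\to\R^d$, and put $a=f'$. If $f$ is linear, the solution is exactly as rough as $u_0$. A nonlinear flux destroys fast oscillations. Lions, Perthame and Tadmor \cite{LPT} measured the nonlinearity by the condition
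\begin{equation}\label{nondeg}
\big|\{v\in[0,1]:\ |\tau+\xi\cdot a(v)|\le\eps\}\big|\le C\eps^\alpha,
\qquad \tau\in\R,\ |\xi|=1,\ \eps>0.
\end{equation}
They conjectured that under this condition every entropy solution satisfies
\begin{equation}\label{conj}
u(t)\in W^{s,1}_{loc}(\R^d)\quad\text{for all } s<\alpha,\ t>0.
\end{equation}
See also \cite{TT} and \cite[Section 1]{CJ} for this statement.

Here is a heuristic reason to doubt (\ref{conj}), for $f\in C^2$. On an interval of length $\Lambda\ll1$, condition (\ref{nondeg}) forces $a$ to vary by $\Delta=\Lambda^{1/\alpha}$. But $a$ may do so by oscillating with period $\Delta$, and then $f$ stays within $\Delta^2$ of an affine function. Mass is transported by $f$, so a wave of amplitude $\Lambda$ survives for a unit time as soon as its wavelength exceeds $\Delta^2/\Lambda$. Its increasing part can be a staircase of small stationary shocks, or \textit{cliffs}, with the following features:
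\begin{itemize}
\item Amplitude of the wave: $\Lambda$.
\item Wavelength: $\Delta^2/\Lambda=\Lambda^{2/\alpha-1}$.
\item Height of a cliff: $\Delta$.
\item Distance between two cliffs: $\Delta^3/\Lambda^2$.
\end{itemize}
The first two items suggest the exponent $\alpha/(2-\alpha)$.

If $d\ge2$, the same device can be used twice. Over the range of a single cliff, the second component of $f$ may stay within $\Delta^{2/\alpha}$ of an affine function. The cliff can then be corrugated in the direction $x_2$, with slope $\Delta^{2-2/\alpha}$, and still satisfy the entropy condition. Corrugations which fill the space between the cliffs have wavelength $\Delta^{2/\alpha+1-2\alpha}$. This suggests the exponent $\alpha/(2+\alpha-2\alpha^2)$.

\subsection{Cliffs and regularity}

Our bounds on the structure functions, uniform in the viscosity, are in the spirit of the analysis of decaying Burgers turbulence by Boritchev \cite{Bor}, which makes rigorous an argument of Aurell, Frisch, Lutsko and Vergassola \cite{AFLV}. It has two halves. A maximum principle bounds the total variation of $u(t)$ uniformly in the viscosity, which gives upper estimates for the moments of increments. Lower estimates come from exhibiting cliffs and measuring the set of increments which straddle them.

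In \cite{Bor} the flux is strongly convex, and a single cliff suffices for the lower estimates. Here the total variation may be infinite, and everything depends on how the number of cliffs grows as their height decreases. We therefore treat each height separately. The maximum principle, applied to $u$ and to its primitive, bounds the variation due to oscillations larger than $\Delta$ in terms of the same quantity for a multiple of $\Delta$. For the lower estimates we build the cliffs described above and count them.

\subsection{Plan of the paper}

Section~\ref{nota} fixes the notation. Earlier work is reviewed in Section~\ref{art}, and our results are stated in Section~\ref{main}. Section~\ref{upper} contains the one-dimensional estimates and a first explicit example. In Section~\ref{flux} we construct fluxes in all dimensions. In Section~\ref{lower} we construct the corresponding solutions and conclude.

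\section{Notation and setup}\label{nota}

\textbf{Agreement:} Throughout, $0<\alpha<1$ and $\beta>0$, and all solutions take values in $[0,1]$. We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ if $X\lesssim Y\lesssim X$. Constants may depend on $d$, on the exponents and on the flux. They never depend on the solution, the viscosity or the scale under consideration. The Lebesgue measure of a set $E$ is $|E|$.

\subsection{Fluxes and Sobolev spaces}

For integer $\beta$, the space $C^\beta$ has its usual meaning. Otherwise it consists of the functions $g\in C^{\lfloor\beta\rfloor}$ for which the H\"older seminorm of order $\beta-\lfloor\beta\rfloor$ of $g^{(\lfloor\beta\rfloor)}$ is finite. This seminorm is denoted by $[g]_\beta$.

Let $\F(d,\alpha,\beta)$ be the class of fluxes $f:[0,1]\to\R^d$ such that $a\in C^\beta$ and (\ref{nondeg}) holds. Since $a$ is bounded, the customary normalisation $\tau^2+|\xi|^2=1$ in (\ref{nondeg}) defines the same class.

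Let $s_d(\alpha,\beta)$ be the supremum of those $s$ for which $u(t)\in W^{s,1}_{loc}$ for all $f\in\F(d,\alpha,\beta)$, all $u_0$ and all $t>0$. Conjecture (\ref{conj}) says that $s_d(\alpha,\beta)\ge\alpha$. We put
\begin{equation}\label{mu}
\mu=\frac1\alpha+\Big(\frac1{\alpha\beta}-1\Big)^+,\qquad
\mu'=\mu+2(1-\alpha\beta)^+.
\end{equation}
Note that $\mu>1$.

If $w\in W^{s,1}_{loc}$ with $0<s<1$, then $\int_Q|w(x+z)-w(x)|\,dx=O(|z|^s)$ as $z\to0$, for every cube $Q$. Conversely, this bound implies that $w\in W^{s',1}_{loc}$ for all $s'<s$.

\subsection{Solutions}\label{facts}

We use the following classical facts \cite{Kru,Daf}. Problem (\ref{law}) has a unique entropy solution, continuous in time with values in $L_{1,loc}$. Entropy solutions obey the comparison principle and have finite speed of propagation. The entropy inequalities are local and are preserved by limits in $L_{1,loc}$.

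Let $\Phi(t,x)$ be smooth with $\nabla_x\Phi\ne0$, and let $v_-<v_+$. The function equal to $v_-$ on $\{\Phi<0\}$ and to $v_+$ on $\{\Phi>0\}$ is an entropy solution provided that, at each point of $\{\Phi=0\}$, the function $g(v)=\Phi_tv+\nabla_x\Phi\cdot f(v)$ satisfies
\begin{equation}\label{chord}
g(v)\ge g(v_-)=g(v_+),\qquad v_-\le v\le v_+.
\end{equation}

For $d=1$ and $a\in C^\beta$ we also consider
\begin{equation}\label{visc}
u_t+f(u)_x=\nu u_{xx},\qquad\nu\ge0,
\end{equation}
where $\nu=0$ refers to the entropy solution. The \textit{potential} $U$ is the continuous function on $[0,\infty)\times\R$ given by $U_x=u$, $U_t=\nu u_x-f(u)$ and $U(0,0)=0$. For $\nu>0$ the solution is classical when $t>0$. As $\nu\to0$, the solutions converge in $L_{1,loc}$ for each $t$, and the potentials converge locally uniformly; see \cite{Kru,KR}.

For $\nu>0$ and $k\in[0,1]$, the function $W=U-kx+tf(k)$ satisfies
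\begin{equation}\label{W}
W_x=u-k,\qquad W_t=\nu W_{xx}\ \text{ wherever }W_x=0.
\end{equation}

\subsection{Notation in Section~\ref{upper}}

There $d=1$, and solutions are defined on $S^1=\R/\Z$. The \textit{structure functions} are
$$
S_p(t,\ell)=\int_{S^1}|u(t,x+\ell)-u(t,x)|^p\,dx,\qquad p>0.
$$
For $0<\Delta\le1$ we put
$$
N(\Delta)=\min_{I}\ \min_{L}\ \max_I|f-L|,
$$
where $I\subset[0,1]$ runs over closed intervals of length $\Delta$ and $L$ over affine functions.

Let $w$ be continuous and $1$-periodic, and let $I=[b,b+\Delta]$. The \textit{crossing number} $\cross(w,I)$ is the largest $n$ for which there are points $x_0<x_1<\dots<x_{2n}=x_0+1$ with
\begin{equation}\label{altern}
w(x_j)<b\ \text{ for even } j,\qquad w(x_j)>b+\Delta\ \text{ for odd } j.
\end{equation}
It is $0$ if there are no such points. It is finite, and lower semicontinuous in $b$. Our substitute for the total variation is
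$$
V_\Delta(w)=\int_\R\cross(w,[b,b+\Delta])\,db.
$$
This is a form of the truncated variation; cf. \cite{Loc}.

\section{State of the art}\label{art}

Lions, Perthame and Tadmor \cite{LPT} proved by velocity averaging that for $C^2$ fluxes satisfying (\ref{nondeg}), one has $u(t)\in W^{s,1}_{loc}$ for $t>0$ and $s<\alpha/(2+\alpha)$. In our notation,
\begin{equation}\label{LPTbound}
s_d(\alpha,1)\ge\frac{\alpha}{2+\alpha}.
\end{equation}
Tadmor and Tao \cite{TT} reached $\alpha/(1+2\alpha)$ under an additional smallness assumption for $\xi\cdot a'$ on the set in (\ref{nondeg}). Gess and Lamy \cite{GL} obtained improvements for fluxes with isolated degeneracies.

For $d=1$ and a strongly convex flux, Oleinik's one-sided estimate \cite{Ole} gives bounded variation. In that case Boritchev \cite{Bor} proved that the time-averaged structure functions are of order $\ell^{\min(p,1)}$ in the inertial range. Property (\ref{conj}) is known for $d=1$ for convex fluxes with a power-law degeneracy \cite{BGJ}, and for smooth fluxes whose second derivative has zeros of finite order \cite{Che,Jab,Mar}.

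The closest predecessor of Section~\ref{upper} is the work of Marconi \cite{Mar}. He used the quantity $N(\Delta)$ to bound from below the length occupied by an oscillation of height $\Delta$. For a general flux with $N(\Delta)\gtrsim\Delta^{\gamma+1}$, his estimate gives every order of differentiability $s<1/(\gamma+1)$. We obtain the optimal order $1/\gamma$.

In the other direction, the known examples show that one cannot go \textit{beyond} $\alpha$: see \cite{DW,CJ,Jun}, and \cite{CHJ} for recent work on oscillating solutions. De Lellis and Westdickenberg \cite{DW} also showed that velocity averaging is sharp for the Burgers equation if the entropy production is allowed to change sign. We know of no earlier entropy solution whose exponent lies strictly below $\alpha$. The title of the preprint \cite{Pre} announces a proof of the conjecture. We do not use it, and Theorem~\ref{final} excludes such a statement in the classes $\F(d,\alpha,\beta)$ with $\alpha\beta<1$.

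\section{Main results}\label{main}

Our main result is Theorem~\ref{final}. With the notation (\ref{mu}), it states that
\begin{equation}\label{mainres}
s_1(\alpha,\beta)=\frac1\mu;\qquad
s_d(\alpha,\beta)\le\frac1{\mu'}<\frac1\mu<\alpha\quad\text{if } d\ge2,\ \alpha\beta<1.
\end{equation}
Thus (\ref{conj}) is false in every dimension as soon as $\alpha\beta<1$. In dimension one it holds throughout $\F(1,\alpha,\beta)$ if and only if $\alpha\beta\ge1$.

For $C^2$ fluxes, (\ref{mainres}) and (\ref{LPTbound}) give
$$
s_1(\alpha,1)=\frac{\alpha}{2-\alpha};\qquad
\frac{\alpha}{2+\alpha}\le s_d(\alpha,1)\le\frac{\alpha}{2+\alpha-2\alpha^2},\quad d\ge2.
$$
The last two bounds differ by less than $\alpha^3$. For $\alpha<1/2$ the upper one is below $\alpha/(1+2\alpha)$, so the additional assumption in \cite{TT} cannot be dropped. Letting $\beta\to0$ in (\ref{mainres}), we see that no positive exponent is valid for all $C^1$ fluxes satisfying (\ref{nondeg}).

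In dimension one we also treat each flux individually. By Theorem~\ref{char}, for $\gamma>1$ the condition $N(\Delta)\gtrsim\Delta^{\gamma+1}$ is necessary and sufficient for the bounds
$$
S_p(t,\ell)\lesssim(\ell/t)^{\min(p/\gamma,\,1)},\qquad p\ne\gamma,
$$
to hold for all solutions and all $\nu\ge0$. No averaging in time is needed.

We do not determine the exact value of $s_d$ for $d\ge2$. We also make no claim about $C^\infty$ fluxes in those dimensions.

\section{Estimates for small-scale quantities in dimension one}\label{upper}

In this section $a\in C^\beta$, and $u$ is a $1$-periodic solution of (\ref{visc}). We first count the increments which straddle a crossing.

\begin{lemm}\label{straddle}
For a continuous $1$-periodic function $w$ and $\ell,\Delta>0$,
$$
\int_{S^1}\big(|w(x+\ell)-w(x)|-\Delta\big)^+dx\le2\ell\,V_\Delta(w).
$$
\end{lemm}

\textbf{Proof.} Let $E_b$ be the set of $x\in S^1$ such that $w(x)<b$ and $w(x+\ell)>b+\Delta$. By Fubini's theorem,
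$$
\int_{S^1}\big(w(x+\ell)-w(x)-\Delta\big)^+dx=\int_\R|E_b|\,db.
$$
For $x\in E_b$, the point $z(x)=\inf\{y>x:\ w(y)>b+\Delta\}$ lies in $(x,x+\ell)$. If $z(x)<z(x')$, then $z(x)<x'$, and $w$ exceeds $b+\Delta$ somewhere in $(z(x),x')$. Hence $z$ takes at most $\cross(w,[b,b+\Delta])$ values modulo $1$, and $|E_b|\le\ell\cross(w,[b,b+\Delta])$. Negative increments are treated by the reflection $x\mapsto-x$, which preserves crossing numbers. $\square$

\medskip
The next lemma is a well-known form of the maximum principle; cf. \cite{Mat}.

\begin{lemm}\label{path}
Let $\nu>0$, $0<t_0<t_1$ and $u(t_1,x)>c$. There is a continuous function $y$ on $[t_0,t_1]$ such that $y(t_1)=x$ and $u(t,y(t))>c$ for all $t$. The same holds with both inequalities for $u$ reversed.
\end{lemm}

\textbf{Proof.} Let $X$ be a weak solution of
$$
dX_r=-a(u(t_1-r,X_r))\,dr+\sqrt{2\nu}\,dB_r,\qquad X_0=x,
$$
for $0\le r\le t_1-t_0$, where $B$ is a Brownian motion. By It\^o's formula, $u(t_1-r,X_r)$ is a bounded continuous martingale. If it reached $c$ almost surely, optional stopping would give $u(t_1,x)=c$. So some trajectory avoids the value $c$, and we take $y(t)=X_{t_1-t}$. $\square$

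\medskip
We come to the key estimate. Inequality (\ref{length}) in its proof is a version of Marconi's length estimate \cite{Mar}, in which a local amplitude $\Lambda$ replaces the supremum norm of $u$.

\begin{lemm}\label{recur}
Let $\nu>0$, $0<t_0<t_1$, $0<\Delta\le\min(\Lambda,1)$ and $N(\Delta)>0$. Then
$$
V_\Delta(u(t_1))\le6\,V_\Lambda(u(t_0))+\frac{16\Lambda^2}{(t_1-t_0)N(\Delta)}.
$$
\end{lemm}

\textbf{Proof.} Fix $I=[b,b+\Delta]$ with $n=\cross(u(t_1),I)\ge1$. Then $I\subset[0,1]$. Apply Lemma~\ref{path} to the points $x_0,\dots,x_{2n-1}$ in (\ref{altern}), and extend the resulting paths by $y_{j+2n}=y_j+1$. We have $u<b$ on the even paths and $u>b+\Delta$ on the odd ones. So consecutive paths never meet, and $y_j<y_{j+1}$ on $[t_0,t_1]$. In particular, crossing numbers do not increase with time.

For even $j$, call $[y_j(t),y_{j+2}(t)]$ a \textit{cell}. There are $n$ cells per period. A cell is \textit{tame} if
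$$
b-\Lambda\le u\le b+\Delta+\Lambda
$$
on it at both times $t_0$ and $t_1$.

\textbf{Cells which are not tame.} Put $I^+=[b+\Delta,b+\Delta+\Lambda]$ and $I^-=[b-\Lambda,b]$. Fix $t\in\{t_0,t_1\}$. Since $u<b$ at the ends of each cell, at most $\cross(u(t),I^+)$ cells contain a value above $b+\Delta+\Lambda$. Likewise, at most $\cross(u(t),I^-)$ of the intervals between consecutive odd paths contain a value below $b-\Lambda$. Each of these intervals meets at most two cells. By monotonicity in time, the number of cells which are not tame is therefore at most
$$
2\cross(u(t_0),I^+)+4\cross(u(t_0),I^-).
$$
The integral of this quantity in $b$ is $6V_\Lambda(u(t_0))$.

\textbf{Tame cells.} Consider a tame cell, with lengths $L_0$ and $L_1$ at times $t_0$ and $t_1$. Let $k\in I$ and $W=U-kx+tf(k)$. We have $W_x<0$ on $y_j$ and $W_x>0$ on $y_{j+1}$.

For $\eta>0$, consider the minimum of $W+\eta t$ over the compact region between these two paths. By the signs of $W_x$, it is not attained on either path. If it were attained at a time $t>t_0$, we would have $W_x=0$, $W_{xx}\ge0$ and $W_t\le-\eta$ there, contrary to (\ref{W}). Letting $\eta\to0$, we get
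$$
\min_{[y_j(t_1),y_{j+1}(t_1)]}W(t_1)\ \ge\min_{[y_j(t_0),y_{j+1}(t_0)]}W(t_0).
$$
In the same way,
$$
\max_{[y_{j+1}(t_1),y_{j+2}(t_1)]}W(t_1)\ \le\max_{[y_{j+1}(t_0),y_{j+2}(t_0)]}W(t_0).
$$
Since the cell is tame, $|W_x|\le2\Lambda$ on it at both times. The two inequalities then yield
$$
\big|W(t_1,y_j(t_1))-W(t_0,y_j(t_0))\big|\le2\Lambda(L_0+L_1).
$$
The paths do not depend on $k$. Thus the difference on the left equals $(t_1-t_0)f(k)$ plus an affine function of $k$. As $k\in I$ is arbitrary,
\begin{equation}\label{length}
(t_1-t_0)N(\Delta)\le2\Lambda(L_0+L_1).
\end{equation}
At each time $t_i$ the tame cells have disjoint interiors and lie in the set $\{|u(t_i)-b|\le2\Lambda\}$. Hence their number is at most
$$
\frac{2\Lambda}{(t_1-t_0)N(\Delta)}\sum_{i=0,1}\big|\{x\in S^1:\ |u(t_i,x)-b|\le2\Lambda\}\big|.
$$
Each term of the sum has integral $4\Lambda$ in $b$. Adding the two contributions proves the lemma. $\square$

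\begin{lemm}\label{variation}
Suppose that $N(\Delta)\gtrsim\Delta^{\gamma+1}$ on $(0,1]$, where $\gamma>1$. Then for $\nu>0$,
$$
V_\Delta(u(t))\lesssim\Delta^{1-\gamma}/t,\qquad t,\Delta>0.
$$
\end{lemm}

\textbf{Proof.} Define $K>1$ by $K^{\gamma-1}=24$, and put $A_j=V_{K^j\Delta}(u(2^{-j}t))$. If $K^j\Delta>1$, then $A_j=0$. Otherwise Lemma~\ref{recur} gives
$$
A_j\le6A_{j+1}+C\,2^j\,24^{-j}\Delta^{1-\gamma}/t.
$$
Therefore $A_0\le C\Delta^{1-\gamma}t^{-1}\sum_{j\ge0}2^{-j}$. $\square$

\begin{theo}\label{char}
For $\gamma>1$, the following assertions are equivalent.
\begin{itemize}
\item[(a)] $N(\Delta)\gtrsim\Delta^{\gamma+1}$ for $0<\Delta\le1$.
\item[(b)] For all $\nu\ge0$, all periodic solutions and $0<\ell\le t/2$,
$$
S_p(t,\ell)\lesssim\left\lbrace\begin{aligned}
&(\ell/t)^{p/\gamma},&&0<p<\gamma,\\
&(\ell/t)\log(t/\ell),&&p=\gamma,\\
&\ell/t,&&p>\gamma.
\end{aligned}\right.
$$
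\item[(c)] For $\nu=0$, all periodic solutions satisfy $S_1(t,\ell)\lesssim(\ell/t)^{1/\gamma}$ for $t,\ell>0$.
\end{itemize}
\end{theo}

\textbf{Proof.} Assume (a). By Lemmas~\ref{straddle} and~\ref{variation},
$$
\int_{S^1}\big(|u(t,x+\ell)-u(t,x)|-\Delta\big)^+dx\lesssim\ell\,\Delta^{1-\gamma}/t
$$
for $\nu>0$, and hence also in the limit $\nu=0$. So the set where the increment exceeds $2\Delta$ in absolute value has measure at most $\min(1,C\ell t^{-1}\Delta^{-\gamma})$. Integrating against $\Delta^{p-1}d\Delta$ over $(0,1)$ gives (b). Since $S_1\le1$, (b) implies (c).

Assume (c). Take $I=[b,b+\Delta]$ and $L$ realising $N=N(\Delta)$. Passing to a frame moving with speed $L'$, we may suppose that $|f|\le N$ on $I$. Let $u_0=b+\Delta$ on $(0,1/2)$ and $u_0=b$ on $(1/2,1)$. The solution takes values in $I$, so its integral over either half-period changes at a rate of at most $2N$. Thus
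$$
S_1(t,1/2)\ge\Delta/2-4Nt.
$$
If $N=0$, this contradicts (c) for large $t$. Otherwise we take $t=\Delta/(16N)$ and find that $\Delta\lesssim(N/\Delta)^{1/\gamma}$, which is (a). $\square$

\medskip
It remains to relate $N$ to condition (\ref{nondeg}).

\begin{lemm}\label{interp}
If $f\in\F(1,\alpha,\beta)$, then $N(\Delta)\gtrsim\Delta^{\mu+1}$.
\end{lemm}

\textbf{Proof.} Let $I$ and $L$ realise $N=N(\Delta)$, and put $g=f-L$. Condition (\ref{nondeg}) gives $\max_I|g'|\gtrsim\Delta^{1/\alpha}$.

On a subinterval of length $r\le\Delta$, the Taylor polynomial $P$ of $g$ of degree $\lceil\beta\rceil$ satisfies $|g-P|\lesssim r^{1+\beta}$ and $|g'-P'|\lesssim r^\beta$. The constants do not depend on $L$. Moreover $\max|P'|\lesssim r^{-1}\max|P|$ on this subinterval. Consequently
$$
\Delta^{1/\alpha}\lesssim N/r+r^\beta.
$$
Choose $r=c\min(\Delta,\Delta^{1/(\alpha\beta)})$ with $c$ so small that the last term can be absorbed. Then $N\gtrsim r\Delta^{1/\alpha}\sim\Delta^{\mu+1}$. $\square$

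\begin{cor}\label{positive}
We have $s_1(\alpha,\beta)\ge1/\mu$.
\end{cor}

\textbf{Proof.} By finite speed of propagation, an entropy solution on the line coincides on any bounded subset of space-time with a periodic one. The scaling $(t,x)\mapsto(Rt,Rx)$ reduces the period to $1$. Now apply Lemma~\ref{interp} and Theorem~\ref{char} with $\gamma=\mu$. $\square$

\medskip
Theorem~\ref{char} already gives explicit fluxes for which the uniform estimate corresponding to (\ref{conj}) is false.

\begin{cor}\label{explicit}
Let $k\ge2$, and let $R$ be large. The flux $f(v)=v^{2k+1}\cos(R/v)$ belongs to $C^k([0,1])$ and satisfies (\ref{nondeg}) with $\alpha=1/(2k-1)$. However, the estimate $S_1(t,\ell)\lesssim(\ell/t)^s$ fails for every $s\in(1/(2k),1)$.
\end{cor}

\textbf{Proof.} We have $f^{(j)}(v)=O(v^{2k+1-2j})$, so $f\in C^k$. Put $q=2k-1$ and $\theta=R/v$. Then
$$
a=R^{q+1}\theta^{-q}\big(\sin\theta+(q+2)\theta^{-1}\cos\theta\big).
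$$
For $R$ large, on each subinterval of $[R,\infty)$ of length $1/10$, one of $|\partial_\theta a|$ and $|\partial^2_\theta a|$ is at least $c\theta^{-q}$ throughout. So the set $\{|\tau\pm a|\le\eps\}$ meets $\{n\le\theta\le n+1\}$ in a set of $\theta$-measure at most $C\min(1,(\eps n^q)^{1/2})$. Since $q>2$, its total measure in $v$ is at most
$$
C\sum_{n\ge1}n^{-2}\min\big(1,(\eps n^q)^{1/2}\big)\lesssim\eps^{1/q}.
$$
Finally $N(\Delta)\le\Delta^{2k+1}$, so assertion (a) of Theorem~\ref{char} fails for $\gamma<2k$. $\square$

\section{Construction of the flux}\label{flux}

In this section $d\ge1$, $\alpha\beta<1$, and $\beta$ is not an integer. We write $\rho(y)=\dist(y,\R\setminus(0,1))$.

Our first lemma makes an arbitrary curve of velocities nondegenerate by a perturbation whose primitive is small. We use a lacunary series, whose coefficients are selected one generation at a time by a standard concentration argument.

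\begin{lemm}\label{profile}
There is $C_0=C_0(d,\alpha,\beta)$ with the following property. For any continuous $p:[0,1]\to\R^d$ and any $h_1,\dots,h_d\in(0,1]$, there exists $G\in C^{1+\beta}(\R;\R^d)$ such that
\begin{equation}\label{Gsize}
|G_i|\le C_0h_i\rho^{1+\beta},\qquad|G_i'|\le C_0,\qquad[G_i']_\beta\le C_0h_i^{-\beta},
\end{equation}
and such that for all $\tau\in\R$, $\xi\ne0$ and $\eps>0$,
\begin{equation}\label{Gnondeg}
\big|\{y\in[0,1]:\ |\tau+\xi\cdot(p+G')(y)|\le\eps\}\big|\le C(\eps/|\xi|)^\alpha.
\end{equation}
Here $C$ depends only on $d,\alpha,\beta$ and an upper bound for $|p|$.
\end{lemm}

\textbf{Proof.} Fix $\varphi\in C_c^\infty(-1,1)$ with $\varphi'=1$ on $[-1/2,1/2]$. Put $B=2\sqrt d\max|\varphi'|$, and fix $K\ge2$ with $K^{1-\alpha}\ge16B\sqrt d$. For $j\ge1$, let $\eps_j=K^{-j}$ and $r_j=\eps_j^{1/\beta}$. We take $G=\sum_{j\ge1}G^j$, where
$$
G^j_i(y)=\eps_jh_ir_j\sum_c X_{j,i,c}\ \varphi\Big(\frac{y-c}{h_ir_j}\Big),
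\qquad c\in h_ir_j\Z\cap[2r_j,1-2r_j].
$$
The coefficients $X_{j,i,c}\in[-1,1]$ will be chosen below.

\textbf{Size of $G$.} At each point at most two terms of the sum over $c$ are nonzero. Hence $|(G^j)'|\le B\eps_j$, and for each $m\ge0$,
$$
|\partial^mG_i^j|\le C(m)\,h_i^{-\beta}(h_ir_j)^{1+\beta-m}.
$$
Moreover $G^j(y)=0$ unless $r_j\le\rho(y)$. Summing in $j$ gives the first two bounds in (\ref{Gsize}). The third follows from
$$
\sum_j\min\big((h_ir_j)^\vartheta,\ z\,(h_ir_j)^{\vartheta-1}\big)\lesssim z^\vartheta,
\qquad z>0,\quad\vartheta=\beta-\lfloor\beta\rfloor\in(0,1).
$$

\textbf{Choice of the coefficients.} Put $p_j=p+\sum_{l<j}(G^l)'$, so that $|p_j|\le\max|p|+B$. Let
$$
m_j=\sup_{\tau\in\R,\ |\xi|=1}\big|\{y\in[0,1]:\ |\tau+\xi\cdot p_j(y)|\le3B\eps_j\}\big|.
$$
We claim that, given $p_j$, the coefficients of $G^j$ can be chosen so that
\begin{equation}\label{mrec}
m_{j+1}\le8B\sqrt d\,K^{-1}m_j+Cjr_j.
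\end{equation}
Take them independent and uniform on $[-1,1]$. Fix $\tau$ and a unit vector $\xi$, and let $Z$ be the measure of the random set
$$
A=\{y\in[0,1]:\ |\tau+\xi\cdot p_{j+1}(y)|\le4B\eps_{j+1}\}.
$$
Since $K\ge2$, the set $A$ is contained in the deterministic set $\{|\tau+\xi\cdot p_j|\le3B\eps_j\}$.

Let $y\in[3r_j,1-3r_j]$. Choose $i$ with $|\xi_i|\ge d^{-1/2}$ and $c$ with $|y-c|\le h_ir_j/2$. Conditionally on all coefficients except $X_{j,i,c}$, the variable $\tau+\xi\cdot p_{j+1}(y)$ is uniform on an interval of length $2|\xi_i|\eps_j$. So $y\in A$ with probability at most $4B\sqrt d/K$. It follows that
$$
\E Z\le4B\sqrt d\,K^{-1}m_j+6r_j.
$$

Cut $[0,1]$ into consecutive intervals of length $2r_j$, the last one possibly shorter. Write $Z=Z'+Z''$, according to the parity of these intervals. No bump meets two intervals of the same parity. Thus $Z'$ is a sum of independent variables with values in $[0,2r_j]$. Using $e^x\le1+2x$ on $[0,1]$, we get
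$$
\E\exp\big(Z'/(2r_j)\big)\le\exp\big(\E Z'/r_j\big),
$$
and likewise for $Z''$. By Markov's inequality, for every $T>0$,
\begin{equation}\label{conc}
Z\le2\,\E Z+4r_jT\quad\text{with probability at least }1-2e^{-T}.
\end{equation}

Only $|\tau|\le\max|p|+4B$ matters in the definition of $m_{j+1}$. There is a deterministic net of at most $C\eps_{j+1}^{-d}$ pairs $(\tau,\xi)$ such that every relevant function $\tau+\xi\cdot p_{j+1}$ is uniformly within $B\eps_{j+1}$ of one given by the net. If $T=Cj$ with $C$ large, the bound in (\ref{conc}) holds on the whole net with positive probability. This proves (\ref{mrec}).

\textbf{Conclusion.} By the choice of $K$,
$$
\eps_{j+1}^{-\alpha}m_{j+1}\le\tfrac12\,\eps_j^{-\alpha}m_j+Cj\,\eps_j^{1/\beta-\alpha}.
$$
Since $1/\beta>\alpha$ and $m_1\le1$, we obtain $m_j\le C\eps_j^\alpha$. Finally $|p+G'-p_j|\le2B\eps_j$. So (\ref{Gnondeg}) holds for $|\xi|=1$ and $\eps=B\eps_j$. The general case follows by monotonicity in $\eps$ and homogeneity. $\square$

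\medskip
We now define the flux on each block $J_n=[2^{-n},2^{1-n}]$, $n\ge1$. Omitting the index $n$, we put
$$
\Lambda=2^{-n},\qquad M=\lceil\Lambda^{1-1/(\alpha\beta)}\rceil,\qquad
\Delta=\frac{\Lambda}{3M},\qquad h=\Delta^{1/(\alpha\beta)-1}.
$$
Then
\begin{equation}\label{scales}
\Lambda\sim\Delta^{\alpha\beta},\qquad M\sim\Delta^{\alpha\beta-1},\qquad(h\Delta)^{\alpha\beta}=\Delta.
\end{equation}
The \textit{nodes} $v_i=\Lambda+i\Delta$, $0\le i\le3M$, cut $J_n$ into intervals $I_i=[v_i,v_{i+1}]$. On $I_i$ we use the variable $y=(v-v_i)/\Delta$. If $d\ge2$, the intervals $I_{3k+1}$, $0\le k<M$, are called \textit{special}. All other intervals are \textit{ordinary}; for $d=1$ this means all of them.

Let $e_1,\dots,e_d$ be the standard basis of $\R^d$, and put $\sigma_k=k/M$. Fix a smooth function $\psi$, equal to $0$ near $0$ and to $1$ near $1$. Put
$$
P(y)=(C_0+1)\big(2y(1-y)\big)^{1+\beta}\ \ge\ (C_0+1)\rho(y)^{1+\beta}.
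$$
\begin{itemize}
\item On an ordinary interval we set
$$
a(v)=\Delta^\beta(p+G')(y).
$$
Here $G$ is given by Lemma~\ref{profile} with all $h_i=1$. If $d=1$, we take $p=P'$. If $d\ge2$, we take $p=P'e_1+\sigma_k\psi(y)e_2$ on $I_{3k}$ and $p=P'e_1+\sigma_k\psi(1-y)e_2$ on $I_{3k+2}$.
\item On the special interval $I_{3k+1}$ we set
$$
a(v)=\Delta^\beta\big(\sigma_ke_2+D(p+G')(y)\big),\qquad D=\diag(1,h^\beta,1,\dots,1).
$$
Here $p=P'e_1$, and $G$ is given by Lemma~\ref{profile} with $h_2=h$ and all other $h_i=1$.
\end{itemize}
Finally, $a(0)=0$ and $f(v)=\int_0^va$.

\begin{lemm}\label{fluxprop}
The flux $f$ belongs to $\F(d,\alpha',\beta)$ for every $\alpha'<\alpha$. Its first component vanishes at $0$ and at all nodes, and
\begin{equation}\label{f1}
0\le f_1\le C_1\Delta^{1+\beta}\quad\text{on }J_n,
\end{equation}
with $C_1$ independent of $n$. On a special interval $I_i$, $i=3k+1$,
\begin{equation}\label{f2}
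\big|f_2(v)-f_2(v_i)-\Delta^\beta\sigma_k(v-v_i)\big|\le C_0h^{1+\beta}f_1(v).
\end{equation}
\end{lemm}

\textbf{Proof.} The integral of $a_1$ over each $I_i$ vanishes. So $f_1=\Delta^{1+\beta}(P+G_1)(y)$ on $I_i$. By (\ref{Gsize}), this gives (\ref{f1}) together with the bound $f_1\ge\Delta^{1+\beta}\rho(y)^{1+\beta}$. The left-hand side of (\ref{f2}) equals $\Delta^{1+\beta}h^\beta|G_2(y)|$, so (\ref{f2}) also follows from (\ref{Gsize}).

\textbf{Smoothness.} The terms of $a$ containing $\sigma_k$ form a smooth bump supported in $I_{3k}\cup I_{3k+1}\cup I_{3k+2}$. The remaining terms give one function for each $I_i$. Extended by zero, all these functions belong to $C^\beta(\R)$ with $[\,\cdot\,]_\beta\lesssim1$. On special intervals, the factor $h^\beta$ in $D$ compensates the factor $h^{-\beta}$ in (\ref{Gsize}).

In each of these two families the supporting intervals have disjoint interiors, and their lengths tend to $0$. So each sum converges in $C^{\lfloor\beta\rfloor}$, and its seminorm is at most twice the supremum of the individual seminorms. Thus $a\in C^\beta$.

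\textbf{Nondegeneracy.} Fix $\tau$, $|\xi|=1$ and $\eps$, and let $E$ be the set in (\ref{nondeg}). By (\ref{Gnondeg}) and (\ref{scales}), the ordinary intervals of $J_n$ contribute at most $C\Lambda(\eps/\Delta^\beta)^\alpha\sim\eps^\alpha$ to $|E|$.

For the special intervals, put $R=\max(\Delta^\beta|D\xi|,\eps)$. Since $|D\xi|\ge h^\beta$, relation (\ref{scales}) gives $R^\alpha\ge\Delta$. By (\ref{Gnondeg}), we have $|E\cap I_{3k+1}|\lesssim\Delta(\eps/R)^\alpha$. This intersection is empty unless
$$
|\tau+\Delta^\beta\xi_2\sigma_k|\le CR.
$$
We claim that at most $CR^\alpha/\Delta$ values of $k$ satisfy this inequality. If $R\ge\Delta^\beta/2$, this is clear from $M\sim\Delta^{\alpha\beta}/\Delta$. Otherwise $|D\xi|<1/2$, which forces $|\xi_2|\ge1/2$. The number of such $k$ is then at most
$$
1+CMR/\Delta^\beta\ \le\ 1+CM(R/\Delta^\beta)^\alpha\ \lesssim\ R^\alpha/\Delta.
$$
Hence $|E\cap J_n|\lesssim\eps^\alpha$ uniformly in $n$. Therefore
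$$
|E|\lesssim\sum_{n\ge1}\min(2^{-n},\eps^\alpha)\lesssim\eps^\alpha(1+|\log\eps|),
$$
which gives (\ref{nondeg}) with any exponent $\alpha'<\alpha$. $\square$

\section{Lower estimates for small-scale quantities}\label{lower}

Until Theorem~\ref{final}, we keep the assumptions and the flux of Section~\ref{flux}. We start with the one-dimensional equation
\begin{equation}\label{oneD}
w_t+f_1(w)_x=0.
\end{equation}

For each $n$, put $\ell=2C_1\Delta^\beta/M^2$. A \textit{staircase} is an interval made of $3M+1$ consecutive intervals $\Pi_0,\dots,\Pi_{3M}$ of length $\ell$, on which we prescribe the values $v_0,\dots,v_{3M}$. By (\ref{scales}), its length is of order
\begin{equation}\label{stairlength}
M\ell\sim\Delta^\beta/M\sim\Lambda^\mu.
\end{equation}
Fill $X_n=(1/(n+1),1/n)$ with as many consecutive staircases of generation $n$ as possible. For large $n$ they cover at least half of $X_n$. On the rest of $X_n$, prescribe the value $\Lambda$. Together with $w_0=0$ for $x\le0$ and $w_0=1$ for $x\ge1$, this defines an initial condition $w_0$. Let $w$ be the corresponding entropy solution of (\ref{oneD}).

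\begin{lemm}\label{persist}
In every staircase, $w(t)=v_i$ on $\Pi_i$ for $M\le i\le2M$ and $0\le t\le1$.
\end{lemm}

\textbf{Proof.} Since $f_1\ge0$, a nondecreasing step function with values in the zero set of $f_1$ is a stationary entropy solution. This follows from (\ref{chord}), and from a passage to the limit if there are infinitely many steps.

Consider the two functions equal on each $X_n$ to $2^{-n}$ and to $2^{1-n}$ respectively, and equal to $w_0$ outside $(0,1)$. Both are of this type, and they enclose $w_0$. By comparison, $w$ takes values in $J_n$ on $X_n$ at all times. So by (\ref{f1}) the potential $U$ of $w$ satisfies
\begin{equation}\label{slow}
U(0,x)-C_1\Delta^{1+\beta}\le U(t,x)\le U(0,x),\qquad x\in\overline{X_n},\ 0\le t\le1.
\end{equation}

Fix a staircase $Y\subset\overline{X_n}$ and $M\le i\le2M$. Let $L$ be the affine function which coincides with $U(0)$ on $\Pi_i$. Its slope is $v_i$. Since $U(0)$ is convex on $Y$, we have $U(0)\ge L$ there. At both ends of $Y$,
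$$
U(0)-L\ge\ell\Delta(1+\dots+M)\ge\ell\Delta M^2/2=C_1\Delta^{1+\beta}.
$$
By (\ref{slow}), $U-L\ge0$ on the bottom and on the lateral sides of $[0,1]\times Y$.

Since $f_1(v_i)=0$, relation (\ref{W}) shows that for the viscous potentials the minimum of $U-L$ over this rectangle is attained on one of these three sides. This property survives the uniform limit $\nu\to0$. So $U\ge L$ in the whole rectangle. On $\Pi_i$ we also have $U(t)\le U(0)=L$, by (\ref{slow}). Thus $U(t)=L$ on $\Pi_i$, and it remains to differentiate in $x$. $\square$

\begin{lemm}\label{lowerone}
There is a sequence $z_n\sim2^{-n\mu}$ such that for large $n$ and all $t\in[0,1]$,
$$
\int_0^1|w(t,x+z_n)-w(t,x)|\,dx\gtrsim n^{-2}z_n^{1/\mu}.
$$
\end{lemm}

\textbf{Proof.} Take $z_n=\lfloor M/2\rfloor\ell$, which is of order $\Lambda^\mu$ by (\ref{stairlength}). Let $x\in\Pi_i$ with $M\le i\le2M-\lfloor M/2\rfloor$. By Lemma~\ref{persist}, the interval $[x,x+z_n]$ straddles $\lfloor M/2\rfloor$ cliffs of height $\Delta$, so the increment is of order $\Lambda$. Such points fill a fixed proportion of $X_n$, and $|X_n|\sim n^{-2}$. $\square$

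\medskip
For $d\ge2$ we corrugate the cliffs which correspond to special intervals. Non-planar shocks between two constant states are described in detail by Serre \cite{Ser}.

\begin{lemm}\label{lowermulti}
Let $d\ge2$. There are an entropy solution $u$ of (\ref{law}) and a sequence $\lambda_n$, tending to $0$ exponentially fast, such that for large $n$ and all $t\in[0,1]$,
$$
\int_{[0,1]^d}|u(t,x+\lambda_ne_2)-u(t,x)|\,dx\gtrsim n^{-2}\lambda_n^{1/\mu'}.
$$
\end{lemm}

\textbf{Proof.} Put
$$
\lambda=\lambda_n=C_0h^{1+\beta}\ell,\qquad\theta(z)=\frac\ell4\sin\frac{\pi z}{\lambda}.
$$
Then $C_0h^{1+\beta}|\theta'|\le1$. By (\ref{scales}) we have $\ell\sim\Delta^{\beta+2-2\alpha\beta}$, so that
\begin{equation}\label{lambda}
\lambda\sim\Delta^{(1+\beta)(1/(\alpha\beta)-1)+\beta+2-2\alpha\beta}=\Delta^{\mu'}.
\end{equation}

The function $w(t,x_1)$ is an entropy solution of (\ref{law}). Consider a staircase of generation $n$ and an index $i=3k+1$ with $M\le i<2M$. Let $c$ be the common end of $\Pi_i$ and $\Pi_{i+1}$, and put
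$$
\Phi(t,x)=x_1-c-\theta(x_2-\Delta^\beta\sigma_kt).
$$
For $x_1\in\Pi_i\cup\Pi_{i+1}$ and $t\le1$, replace $w$ by the function equal to $v_i$ where $\Phi<0$ and to $v_{i+1}$ where $\Phi>0$. The function $g$ in (\ref{chord}) is
$$
g(v)=f_1(v)-\theta'\,\big(f_2(v)-\Delta^\beta\sigma_kv\big).
$$
By (\ref{f2}) and the bound on $\theta'$, we have $0\le g(v)-g(v_i)\le2f_1(v)$ on $I_i$. As $f_1(v_{i+1})=0$, condition (\ref{chord}) holds.

By Lemma~\ref{persist}, the replacement changes $w$ only where $|x_1-c|\le\ell/4$. Since the entropy inequalities are local, we again have an entropy solution. Different replacements concern disjoint slabs. We perform all of them, generation by generation. The resulting solutions converge uniformly, because $\Delta\to0$. Their limit $u$ is an entropy solution for $0\le t\le1$, and we continue it for $t>1$ by solving (\ref{law}).

The shift by $\lambda e_2$ changes $\theta$ into $-\theta$. So each corrugated cliff of generation $n$ produces an increment of size $\Delta$ on a subset of $[0,1]^d$ of measure of order $\ell$. For large $n$, the number of these cliffs is of order $n^{-2}/\ell$. The integral is therefore at least a constant times $n^{-2}\Delta$, and we conclude by (\ref{lambda}). $\square$

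\medskip
We can now collect our results. The parameters $0<\alpha<1$ and $\beta>0$ are again arbitrary.

\begin{theo}\label{final}
We have $s_1(\alpha,\beta)=1/\mu$. If $d\ge2$ and $\alpha\beta<1$, then $s_d(\alpha,\beta)\le1/\mu'$. In both cases, for every $s<1$ above the stated value there are a flux $f\in\F(d,\alpha,\beta)$ and an entropy solution $u$ such that
$$
u(t)\notin W^{s,1}_{loc}(\R^d)\quad\text{for all }t\in[0,1].
$$
In particular, conjecture (\ref{conj}) fails in $\F(d,\alpha,\beta)$ for every $d\ge1$ whenever $\alpha\beta<1$.
\end{theo}

\textbf{Proof.} In view of Corollary~\ref{positive}, we only have to produce the examples.

\textbf{Case $\alpha\beta<1$.} The exponents (\ref{mu}) are continuous in $(\alpha,\beta)$. So we can choose $\tilde\alpha\in(\alpha,1)$ and a non-integer $\tilde\beta>\beta$, with $\tilde\alpha\tilde\beta<1$, such that $s$ still exceeds the value associated with $(\tilde\alpha,\tilde\beta)$. By Lemma~\ref{fluxprop}, the flux built with these parameters belongs to $\F(d,\alpha,\beta)$. Lemma~\ref{lowerone} for $d=1$, and Lemma~\ref{lowermulti} for $d\ge2$, give a solution whose increments over a shift $z$ are not $O(|z|^s)$ in $L_1([0,1]^d)$, for any $t\in[0,1]$.

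\textbf{Case $d=1$, $\alpha\beta\ge1$.} Here $1/\mu=\alpha$, and examples are known \cite{DW,CJ}. We recall one. The flux $f(v)=v^{1+1/\alpha}$ belongs to $\F(1,\alpha,\beta)$. Cut each $X_n$ into $2^n$ intervals of equal length $z_n$. Let $Z$ consist of their ends and of $\R\setminus(0,1)$, and put
$$
u_0(x)=\Big(\frac\alpha4\dist(x,Z)\Big)^\alpha.
$$
The Lipschitz constant of $a(u_0)$ is at most $1/2$. So for $t\le1$ the characteristic maps $x\mapsto x+ta(u_0(x))$ are uniformly bi-Lipschitz and fix $Z$. It follows that $u(t,x)\sim\dist(x,Z)^\alpha$. The increment over the distance $z_n/2$ is thus of order $z_n^\alpha$ on a fixed proportion of $X_n$. Hence $u(t)\notin W^{s,1}_{loc}$ for $s>\alpha$. $\square$

\end{document}
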